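\documentclass[leqno,a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Mx}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newenvironment{pr}{\begin{proof}[\textbf{Proof}]}{\end{proof}}

\title{Low regularity inextendibility of maximal vacuum developments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximal globally hyperbolic development of smooth vacuum data, in any dimension, can be extended with a Lipschitz or log-Lipschitz metric only across a Cauchy horizon: every added point lies on an inextendible causal curve that never meets the development. No symmetry, genericity or asymptotics are assumed, and the extension need not solve any field equation. It follows that no strongly causal extension of this regularity removes a first singularity, and in particular none removes a spacelike singularity. The underlying estimate also yields a version of the breakdown criteria of Klainerman--Rodnianski and Wang in which no condition is imposed on the mean curvature.
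\vskip 1em
\noindent
\emph{Keywords:} Inextendibility, low regularity, Einstein vacuum equations, Cauchy horizons, first singularities, breakdown criteria
\medskip

\noindent
\emph{MSC2020:} 83C75, 83C05, 53C50, 35Q76
\end{abstract}

\section{Introduction}

The singularity theorems predict incomplete geodesics, but they do not say what stops them. In particular they leave open the possibility, discussed by Hawking and Ellis \cite[Sec.~8.4]{HE73}, that the metric merely loses some differentiability and then carries on. To exclude this one has to prove inextendibility in a class of rough metrics.

The known results are mostly of two kinds. Those of the first kind deduce inextendibility from timelike geodesic completeness. They cover continuous and Lipschitz extensions \cite{GLS18,GL18,MS19} and, by the work of Grant, Kunzinger and S\"amann \cite{GKS19} and its recent strengthening \cite{BHS26}, extensions as Lorentzian length spaces. These theorems are very general, but their hypothesis rules out the incomplete observers one would like to understand. Results of the second kind do concern singular spacetimes. They began with Sbierski's theorem on the Schwarzschild solution \cite{Sbi18} and now include further explicit models \cite{Sbi22,Mie24,Mos26} as well as weak null singularities inside black holes \cite{Sbi24,LS26,CS26}. Each of them starts from a detailed description of the geometry near the singularity. For a general solution of the Einstein equations no such description is available.

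In this paper we obtain inextendibility from the field equations alone. Our main result (Theorem~\ref{thm-main}) reads as follows.

\begin{quote}
\emph{Let $M$ be the maximal globally hyperbolic development of smooth vacuum initial data, and let $\tilde M$ be an extension of $M$ with a locally Lipschitz, or log-Lipschitz, metric. Then every point of $\tilde M\setminus M$ lies on an inextendible causal curve that does not meet $M$.}
\end{quote}

Thus passing to such metrics never enlarges the domain of dependence of the initial hypersurface. A smooth vacuum solution cannot end by forming a kink or a shock-like front across which the metric stays Lipschitz. A spatially closed maximal development has no globally hyperbolic extension in this class at all (Corollary~\ref{cor-gh}). First singularities, and hence spacelike singularities, cannot be removed in a strongly causal extension, however complicated the approach to them may be (Corollary~\ref{cor-first}). The exception for Cauchy horizons is unavoidable, as the Kerr and Taub--NUT solutions show.

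The theorem is a continuation principle in which we are not free to choose the gauge. The coordinates of an extension satisfy no equation, so the classical theory in wave coordinates does not apply to them. We work instead with the covariant equation $\Box R=R*R$ for the curvature tensor $R$. The difficulty is the quadratic term. In the breakdown criterion of Klainerman and Rodnianski \cite{KR10} it is controlled by a parametrix on rough null cones. Our observation is that it can be controlled by interpolation. The curvature is the derivative of a bounded connection, so that, schematically, $\|R\|_{L^4}^2\lesssim\|\nabla R\|_{L^2}$ in spacetime, and the energy estimates become linear. In four dimensions the whole curvature tensor is determined by the second derivatives of a single timelike vector field. This leads to a second result (Theorem~\ref{thm-break}), a breakdown criterion of the type proved in \cite{KR10,Wan12}, valid for every foliation with lapse bounded above and below.

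The paper is organised as follows. Section~\ref{sec-dev} collects what we need on the Cauchy problem. In Section~\ref{sec-ext} we introduce extensions and caps, and show that a maximal development cannot end at the tip of a cap of bounded geometry. Section~\ref{sec-curv} contains the curvature estimates. The inextendibility results are proved in Section~\ref{sec-main} and the breakdown criterion in Section~\ref{sec-break}. Section~\ref{sec-rel} compares these results with earlier work and describes what remains open.

\section{A short review of maximal developments}\label{sec-dev}

A \emph{spacetime} is a connected smooth manifold of dimension $n+1\ge3$ with a continuous, time-oriented Lorentzian metric. Causal curves are locally Lipschitz, and $\eta$ denotes the Minkowski metric. A smooth spacetime is \emph{vacuum} if $\Ric=\lambda g$ for a constant $\lambda$. A \emph{development} of smooth initial data $(\Sigma,h,k)$ is a globally hyperbolic vacuum spacetime that contains $\Sigma$ as a Cauchy hypersurface and induces these data. The data need not be complete. We use three standard facts.

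\begin{enumerate}[label=(\Alph*)]
\item\label{A} All developments of given data embed isometrically, fixing $\Sigma$, into one \emph{maximal development}. The latter is also the maximal development of each of its smooth spacelike Cauchy hypersurfaces. Two vacuum metrics with the same $\lambda$ that induce the same data on a spacelike hypersurface agree near it in Gaussian normal coordinates. See \cite{CBG69,Rin09,Sbi16}.
\item\label{B} In a smooth globally hyperbolic spacetime, every compact, acausal, spacelike hypersurface with boundary lies in a smooth spacelike Cauchy hypersurface. Every such Cauchy hypersurface is the zero set of a Cauchy temporal function \cite{BS06}.
\item\label{C} Suppose that vacuum data $(h_\sigma,k_\sigma)$ on the closed unit ball of $\R^n$, with constants $\lambda_\sigma\to0$, converge in $C^\infty$ to the flat data $(\delta,0)$ as $\sigma\to0$. Then for small $\sigma$ the data on the open ball have a development in which the future unit normal geodesic from the centre is defined on $[0,\frac12]$. This is local existence and Cauchy stability at Minkowski space \cite[Secs.~7.5, 7.6]{HE73}, \cite{Rin09}.
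\end{enumerate}

The following consequence is well known. We include a proof because it is the only place where maximality enters.

\begin{lem}\label{lem-glue}
Let $M$ be a maximal development and $B\subseteq M$ a compact, acausal, spacelike disc of dimension $n$, with interior $B^\circ$. Let $M'$ be a development of the data on $B^\circ$. Then a future-directed timelike geodesic starting on $B^\circ$ exists in $M$ for at least as long as it does in $M'$.
\end{lem}
\begin{pr}
By \ref{B}, $B\subseteq\Sigma=\{t=0\}$ for a Cauchy temporal function $t$ on $M$. Fix $z\in I^+(B^\circ)\subseteq M'$ and set
\[
P=I^-(z)\cap I^+(B^\circ),\qquad Z=J^-(z)\cap J^+(B^\circ).
\]
The set $Z$ is compact. By \ref{A} there are a relatively compact open neighbourhood $O$ of $Z\cap B^\circ$ and an isometric embedding $\psi$ of a neighbourhood of $\bar O$ into $M$, fixing the points of $B^\circ$, with $t\circ\psi>0$ on $\bar O\cap I^+(B^\circ)$. Choose $\eps>0$ with $t\circ\psi\ge\eps$ on $Z\cap\partial O$.

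Glue $P$ to $W=\{t<\eps\}\subseteq M$ by the restriction of $\psi$ to $G=\{x\in P\cap O:t(\psi(x))<\eps\}$. By the choice of $\eps$ the graph of $\psi|_G$ is closed in $P\times W$, so the result is a Hausdorff vacuum spacetime. A timelike curve that is past inextendible in $P$ converges in $M'$ to a point of $Z\cap B^\circ$, and so enters $G$. Hence every inextendible timelike curve in the glued spacetime meets $W$, and therefore meets $\Sigma$. It does so only once, because $\Sigma$ is spacelike and separating.

The glued spacetime is thus a development of $\Sigma$, and embeds into $M$. Every compact geodesic segment as in the statement lies in $P\cup B^\circ$ for a suitable $z$.
\end{pr}

Finally, the Bianchi identities and commutation of derivatives give, in any vacuum spacetime,
\begin{equation}\label{eq-wave}
\Box\nabla^{k-1}R=\sum_{i+j=k-1}\nabla^iR*\nabla^jR\qquad(k\ge1).
\end{equation}
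Here $*$ denotes a linear combination of metric contractions of the tensor product.

\section{Extensions and caps}\label{sec-ext}

Set $\omega(r)=r\log(1/r)$ for $0<r\le1/e$.

\begin{defi}
An \emph{extension} of a smooth spacetime $(M,g)$ is a smooth, time orientation preserving, isometric embedding of $M$ onto a proper open subset of a spacetime $(\tilde M,\tilde g)$. We identify $M$ with its image. The extension is \emph{log-Lipschitz} if locally, in charts, $|\tilde g(x)-\tilde g(x')|\le C\omega(|x-x'|)$.

The \emph{future boundary} $\partial^+M$ consists of the points $\gamma(0)\notin M$, where $\gamma\colon[-1,0]\to\tilde M$ is smooth, future-directed and timelike with $\gamma([-1,0))\subseteq M$. The \emph{past boundary} $\partial^-M$ is defined dually.
\end{defi}

Every locally Lipschitz extension is log-Lipschitz. A log-Lipschitz metric, on the other hand, may be nowhere differentiable.

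Our analysis takes place in regions of the following shape. For $b,\kappa>0$ let
\[
\Omega=\{(t,y)\in\R\times\R^n:-b<t<-\kappa|y|^2\},
\]
and write $\Omega_s=\Omega\cap\{t<s\}$ and $S_s=\bar\Omega\cap\{t=s\}$.

\begin{defi}
A \emph{cap} in a smooth spacetime $M$ is a chart of $M$ whose image contains $\bar\Omega\setminus\{0\}$, such that on this set $\partial_t$ is future-directed timelike, and the level sets of $t$ and the paraboloid $t=-\kappa|y|^2$ are spacelike.
\end{defi}

We regard $\bar\Omega\setminus\{0\}$ as a subset of $M$. A past-directed causal curve starting in $\Omega$ remains in $\Omega$ until it reaches the compact base $S_{-b}$. The tip of a cap need not correspond to a point of $M$. The next result shows that it does if the geometry is bounded.

\begin{prop}\label{prop-cont}
Let $\Omega$ be a cap in a maximal development $M$, and let $N$ be a smooth function on $\Omega$ with $c\le N\le1/c$ for some $c>0$. Suppose that, in the frame $(N^{-1}\partial_t,\partial_{y^1},\dots,\partial_{y^n})$,
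\begin{enumerate}[label=(\roman*)]
\item the components of $g$ tend to $\eta$ at the origin,
\item the components of $\nabla^jR$ are bounded on $\Omega$ for each $j\ge0$,
\item parallel transport along curves in $\Omega$ of Euclidean length at most $\ell$ is $I+o(1)$, uniformly as $\ell\to0$.
\end{enumerate}
Then there is a timelike geodesic $\gamma\colon[-s_0,0]\to M$ such that $\gamma(s)\in\Omega$ for $s<0$ and the coordinates of $\gamma(s)$ tend to $0$ as $s\nearrow0$.
\end{prop}
\begin{pr}
By (iii) and a continuity argument, a geodesic $s\mapsto\exp(sv)$, $0\le s\le1$, whose initial velocity has small frame components $v$, has velocity $v+o(|v|)$ for as long as it stays in $\Omega$. Consider the geodesics leaving the points $(-1/i,0)$ with velocity $-N^{-1}\partial_t$. They stay in $\Omega$, within a narrow cone about the $t$-axis, for a parameter time $s_0$ independent of $i$. Passing to a subsequential limit and reversing the parameter, we obtain a unit speed timelike geodesic $\gamma\colon[-s_0,0)\to\Omega$ that tends to the origin. The frame components of $\dot\gamma$ tend to $(1,0,\dots,0)$. By (i) and (iii) there is a parallel orthonormal frame $(e_a)$ along $\gamma$, with $e_0=\dot\gamma$, whose matrix of components tends to $I$. Suppose, for a contradiction, that $\gamma$ is future inextendible in $M$.

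Let $V=\{(v^0,v')\in\R\times\R^n:|v^0|\le c^2/10,\ |v'|\le1\}$, and for small $\sigma>0$ set
\[
\Phi_\sigma(v)=\exp_{\gamma(-\sigma/4)}(\sigma v^ae_a),\qquad v\in V.
\]
At $\gamma(-\sigma/4)$ we have $t\le-c\sigma/5$. Along the geodesics in question we therefore have $t\le-c\sigma/10+o(\sigma)$ and $|t|+|y|=O(\sigma)$. So $\Phi_\sigma$ is defined on $V$ and takes values in $\Omega$.

We claim that $\sigma^{-2}\Phi_\sigma^*g\to\eta$ in $C^\infty(V)$. Let $\theta$ and $A$ be the radially parallel orthonormal coframe of $\sigma^{-2}g$ and its connection form, pulled back to $V$. Let $R_j$ denote the components of the $j$-th derivative of the curvature in this frame. By (ii) and (iii), $R_j=O(\sigma^{j+2})$. The structure equations give
\begin{align*}
\theta^a_\mu(v)&=\delta^a_\mu+\int_0^1s\,v^bA^a_{b\mu}(sv)\,ds,\\
A^a_{b\mu}(v)&=\int_0^1s\,v^c\big((R_0)^a{}_{bcd}\,\theta^d_\mu\big)(sv)\,ds,
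\end{align*}
and moreover $\partial R_j=\theta*R_{j+1}+A*R_j$. By induction on $m$, these identities show that $\theta-I$, $A$ and all $R_j$ tend to zero in $C^m(V)$. This proves the claim. Together with (iii) it also gives $D\Phi_\sigma=\sigma(I+o(1))$ in the frame of the statement. Hence $B_\sigma=\Phi_\sigma(V\cap\{v^0=0\})$ is an embedded spacelike disc, and any two of its points satisfy $|\Delta t|\le o(1)|\Delta y|$.

Next we check that $B_\sigma$ is acausal in $M$ for small $\sigma$. By the last estimate, no causal curve within $\Omega$ joins two of its points. A past-directed causal curve from $B_\sigma$ that leaves $\Omega$ passes through $S_{-b}$, so it suffices to show that $B_\sigma\cap J^-(S_{-b})=\emptyset$. Being inextendible, $\gamma$ leaves the compact set $J^+(S_{-b})\cap J^-(S_{-b})$. Thus $\gamma(s)\notin J^-(S_{-b})$ for all $s$ close to $0$. For a fixed such $s$ and all small $\sigma$ we have $B_\sigma\subseteq I^+(\gamma(s))$, which gives the assertion.

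Now $\gamma$ is the normal geodesic through the centre of $B_\sigma$. By \ref{C} and Lemma~\ref{lem-glue} it exists in $M$ up to the parameter $-\sigma/4+\sigma/2>0$, a contradiction.
\end{pr}

\section{Curvature estimates}\label{sec-curv}

In this section $\Omega$ is a cap in a vacuum spacetime, and $|\cdot|$ is the Euclidean norm of coordinate components. We assume that $g$ extends continuously to $\bar\Omega$, with
\begin{equation}\label{eq-near}
g(0)=\eta,\qquad|g-\eta|\le\delta_0,
\end{equation}
where $\delta_0>0$ is a small dimensional constant.

For $-b/2\le s<0$ the domains $\Omega_s$ are convex and contain a fixed ball $B_0$. The metric is smooth on each $\bar\Omega_s$, but we have no control of its derivatives as $s\to0$. Constants $C$ may depend on the cap and on the order of differentiation. They do not depend on the times $s,t_1,t_2$ or on the numbers $L,K$ below.

\begin{defi}
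Let $L\ge1$ and $-b/2\le t_2<0$. An \emph{$L$-frame} on $\bar\Omega_{t_2}$ consists of smooth vector fields $X_0,\dots,X_n$ with $|X_a-\partial_a|\le\delta_0$ and $|\nabla X_a|\le L$.
\end{defi}

Given an $L$-frame, define
\[
u_{-1}=L,\qquad u_j=Lu_{j-1}+|\nabla^jR|\quad(j\ge0).
\]
The next lemma says that the connection may be treated as a curvature derivative of order $-1$. Its proof adapts the pointwise form of the Gagliardo--Nirenberg inequality, cf.\ \cite{MSh99}.

\begin{lem}\label{lem-int}
Suppose that $\bar\Omega_{t_2}$ carries an $L$-frame. Let $k\ge1$, and set $\vartheta_j=\frac{j+1}{k+1}$ and $p_j=2/\vartheta_j$. Then for $-b/2\le s\le t_2$ and $0\le j\le k$,
\begin{equation}\label{eq-int}
\|u_j\|_{L^{p_j}(\Omega_s)}\le CL^{1-\vartheta_j}\|u_k\|_{L^2(\Omega_s)}^{\vartheta_j}.
\end{equation}
In particular, if $i,j\ge0$ and $i+j=k-1$, then
\begin{equation}\label{eq-tame}
\|u_iu_j\|_{L^2(\Omega_s)}\le CL\|u_k\|_{L^2(\Omega_s)}.
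\end{equation}
\end{lem}
\begin{pr}
Let $f$ be a component of $\nabla^jR$ in the frame $(X_a)$. Then $|\partial f|\le Cu_{j+1}$, and
\begin{equation}\label{eq-div}
f=\sum_aX_a(F_a)+G,\qquad|F_a|\le Cu_{j-1},\quad|G|\le CLu_{j-1}.
\end{equation}
For $j\ge1$ this is the formula for the components of a covariant derivative. For $j=0$ it holds because, up to sign,
\[
R(X_a,X_b,X_c,X_d)=X_a\big(g(\nabla_{X_b}X_c,X_d)\big)-X_b\big(g(\nabla_{X_a}X_c,X_d)\big)+O(L^2).
\]

Write $\Mx u$ for the Hardy--Littlewood maximal function of $u$, extended by zero outside $\Omega_s$. Let $x\in\Omega_s$ and $0<\ell\le1/L$. The ball $(1-\ell)x+\ell B_0$ lies in $\Omega_s$. Choose a smooth $\varphi\ge0$ supported in it, with $\int\varphi\,d\mathrm{vol}_g=1$ and $\varphi+\ell|\partial\varphi|\le C\ell^{-n-1}$. Since $|\dv X_a|\le CL$, integration by parts in \eqref{eq-div} gives
\[
\Big|\int f\varphi\,d\mathrm{vol}_g\Big|\le C\ell^{-1}\Mx u_{j-1}(x).
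\]
Integrating $\partial f$ along the segments from $x$ to the points of the ball gives
\[
\Big|f(x)-\int f\varphi\,d\mathrm{vol}_g\Big|\le C\ell\,\Mx u_{j+1}(x).
\]
As $u_{j+1}\ge L^2u_{j-1}$, we may take $\ell^2=\Mx u_{j-1}(x)/\Mx u_{j+1}(x)$. The same inequality bounds the term $Lu_{j-1}$ in $u_j$, and we obtain
\[
u_j^2\le C\,\Mx u_{j-1}\,\Mx u_{j+1}\qquad\text{on }\Omega_s.
\]

Let $m_j=\|u_j\|_{L^{p_j}(\Omega_s)}$, with $p_{-1}=\infty$ and $m_{-1}=L$. H\"older's inequality and the maximal theorem yield $m_j^2\le Cm_{j-1}m_{j+1}$ for $0\le j<k$. So $j\mapsto\log m_j+C'j^2$ is convex for a suitable $C'$, which proves \eqref{eq-int}. If $i+j=k-1$ then $\vartheta_i+\vartheta_j=1$, and \eqref{eq-tame} follows from H\"older's inequality.
\end{pr}

\begin{prop}\label{prop-energy}
For each $j\ge0$ there is a constant $C_j$ with the following property. For every $t_1\in[-b/2,0)$ there is $D=D(j,t_1)$ such that, whenever $t_1\le t_2<0$ and $\bar\Omega_{t_2}$ carries an $L$-frame,
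\[
\sup_{\Omega_{t_2}}|\nabla^jR|\le D\,L^{C_j}e^{C_jL|t_1|}.
\]
\end{prop}
\begin{pr}
Let $\langle\cdot,\cdot\rangle$ be the positive definite inner product on tensors for which the frame is orthonormal. Its covariant derivative is $O(L)$. Fix $k\ge1$, put $U=\nabla^{k-1}R$, and define
\begin{align*}
Q_{\mu\nu}&=\langle\nabla_\mu U,\nabla_\nu U\rangle-\tfrac12g_{\mu\nu}\langle\nabla^\alpha U,\nabla_\alpha U\rangle,\\
J^\mu&=-Q^\mu{}_\nu X_0^\nu+\Big(L^{2k+4}+\sum_{i=0}^{k-1}L^{2(k-i)}\langle\nabla^iR,\nabla^iR\rangle\Big)X_0^\mu.
\end{align*}
The tensor $Q$ satisfies the dominant energy condition. So $J$ is future-directed causal, and $dt(J)$ is comparable to $u_k^2$. Furthermore,
\begin{equation}\label{eq-Q}
\nabla^\mu Q_{\mu\nu}=\langle\Box U,\nabla_\nu U\rangle+\langle\nabla^\mu U,[\nabla_\mu,\nabla_\nu]U\rangle+O(L|\nabla U|^2).
\end{equation}
With \eqref{eq-wave} this gives
\[
|\dv J|\le CLu_k^2+Cu_k\sum_{i+i'=k-1}u_iu_{i'}.
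\]

Let $E(s)=\int_{S_s}u_k^2\,dy$, and apply the divergence theorem on $\Omega_s\setminus\Omega_{t_1}$. The flux leaving through the paraboloid is non-negative. Hence \eqref{eq-tame} yields the linear inequality
\[
E(s)\le CE(t_1)+CL\int_{-b}^sE(s')\,ds',\qquad t_1\le s\le t_2.
\]
On $[-b,t_1]$ we have $E\le DL^{2k+4}$, because $g$ is smooth on $\bar\Omega_{t_1}$. By Gronwall's lemma, with a new $D=D(k,t_1)$,
\[
\|u_k\|_{L^2(\Omega_{t_2})}\le DL^{k+3}e^{CL|t_1|}.
\]

Given $j$, choose $k\ge j+1$ so large that $p_{j+1}>n+1$. The frame components $f$ of $\nabla^jR$ satisfy $|f|+|\partial f|\le Cu_{j+1}$. The claim now follows from \eqref{eq-int} and Morrey's inequality, whose constant is uniform on the domains $\Omega_{t_2}$.
\end{pr}

If $g$ is Lipschitz, the coordinate frame is an $L$-frame with $L$ independent of $t_2$, and all derivatives of the curvature are bounded. If $g$ is only log-Lipschitz, a frame has to be constructed. We do this with Korn's inequality, in the spirit of John's theorem on rotation and strain \cite{Joh61}. The signature plays no role in the argument.

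\begin{lem}\label{lem-frame}
Suppose that $g$ is log-Lipschitz on $\bar\Omega$. There are constants $K_0$ and $C$ such that the following holds. If $-b/2\le t_2<0$, $K\ge K_0$ and $|R|\le K$ on $\bar\Omega_{t_2}$, then
\begin{enumerate}[label=(\roman*)]
\item parallel transport along any curve in $\bar\Omega_{t_2}$ of Euclidean length $\ell\le1/K$ differs from $I$ by at most $C\omega(\ell)$,
\item $\bar\Omega_{t_2}$ carries an $L$-frame with $L=C\log K$.
\end{enumerate}
\end{lem}
\begin{pr}
For $x,x'\in\bar\Omega_{t_2}$ let $P_{xx'}$ be the matrix of parallel transport from $x'$ to $x$ along the straight segment. Let $r\le1/K$ be maximal such that
\begin{equation}\label{eq-boot}
|P_{xx'}-I|\le|x-x'|^{1/2}\qquad\text{whenever }|x-x'|\le r.
\end{equation}
Since $g$ is smooth on $\bar\Omega_{t_2}$, we have $r>0$. We will improve \eqref{eq-boot}.

Fix $x$ and $\rho\le r$. The set $D_\rho(x)=\{x'\in\bar\Omega_{t_2}:|x'-x|\le\rho\}$ is convex and contains a ball of radius $\rho/C$. The rows of $\theta(x')=P_{xx'}$ form the coframe obtained by transporting the coordinate coframe radially from $x$. The variation of parallel transport is an integral of the curvature, so by \eqref{eq-boot} this coframe satisfies
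\begin{equation}\label{eq-rad}
|\nabla\theta|\le CK\rho\qquad\text{on }D_\rho(x),
\end{equation}
and so does the dual frame. In particular $|d\theta|\le CK\rho$. Since $K\rho^2\le\rho$, the homotopy formula of the Poincar\'e lemma provides a map $z\colon D_\rho(x)\to\R^{n+1}$ with $\theta=Dz+O(\rho)$.

Let $G$ be the constant matrix $g(x)$. Parallel transport is isometric, so $\theta^TG\theta=g(x')=G+O(\omega(\rho))$. By \eqref{eq-boot}, $|\theta-I|^2\le\rho\le\omega(\rho)$. Therefore the symmetric part of $G(\theta-I)$ is $O(\omega(\rho))$, and so is the symmetrised gradient of $x'\mapsto G(z(x')-x')$. Korn's inequality bounds the $L^2$-distance of a gradient from the constant matrices by the $L^2$-norm of its symmetric part. On convex domains its constant depends only on the dimension and the ratio of diameter to inradius \cite{KO88}. Hence the mean oscillation of $\theta$ on $D_\rho(x)$ is at most $C\omega(\rho)$.

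We apply this with the radii $2^{-i}\rho$. Since $\theta(x)=I$ and $\sum_i\omega(2^{-i}\rho)\le C\omega(\rho)$, summation gives
\begin{equation}\label{eq-mean}
\frac1{|D_\rho(x)|}\int_{D_\rho(x)}|P_{xx''}-I|\,dx''\le C\omega(\rho).
\end{equation}
Now let $|x-x'|=\rho\le r$. The set $D_\rho(x)\cap D_\rho(x')$ contains $D_{\rho/2}(\frac{x+x'}2)$. By \eqref{eq-mean} it contains a point $x''$ with $|P_{xx''}-I|+|P_{x'x''}-I|\le C\omega(\rho)$. By \eqref{eq-rad}, $|P_{xx'}P_{x'x''}-P_{xx''}|\le CK\rho^2$. Consequently
\begin{equation}\label{eq-P}
|P_{xx'}-I|\le C\omega(|x-x'|)\qquad\text{whenever }|x-x'|\le r.
\end{equation}
For large $K_0$ the right hand side is at most $\frac12|x-x'|^{1/2}$. By continuity, $r=1/K$.

Assertion (i) follows from \eqref{eq-rad} and \eqref{eq-P}, with $x$ the initial point of the curve and $\rho=\ell$. For (ii), take a smooth partition of unity $(\chi_i)$ on $\bar\Omega_{t_2}$ subordinate to sets $D_r(x_i)$ of bounded overlap, with $|d\chi_i|\le C/r$. Put $Y_{ia}(x)=P_{xx_i}\partial_a$ and $X_a=\sum_i\chi_iY_{ia}$. Then $|X_a-\partial_a|\le C\omega(r)\le\delta_0$. Since $\sum_id\chi_i=0$,
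\[
\nabla X_a=\sum_id\chi_i\otimes(Y_{ia}-\partial_a)+\sum_i\chi_i\nabla Y_{ia}=O\big(\omega(r)/r+Kr\big)=O(\log K).\qedhere
\]
\end{pr}

The last two results combine as in the logarithmic argument of Beale, Kato and Majda \cite{BKM84}.

\begin{thm}\label{thm-cap}
Let $\Omega$ be a cap in a vacuum spacetime such that $g$ is log-Lipschitz on $\bar\Omega$ and satisfies \eqref{eq-near}. Then conditions (i)--(iii) of Proposition~\ref{prop-cont} hold with $N=1$.
\end{thm}
\begin{pr}
Let $-b/2\le t_1\le t_2<0$ and $K=K_0+\sup_{\Omega_{t_2}}|R|$. Lemma~\ref{lem-frame}(ii) and Proposition~\ref{prop-energy} give
\[
K\le K_0+D(t_1)\,(\log K)^CK^{C|t_1|},
\]
with $C$ independent of $t_1$ and $t_2$. Fix $t_1$ so that $C|t_1|\le\frac12$. Then $K$ is bounded independently of $t_2$. So all the sets $\bar\Omega_{t_2}$ carry $L$-frames with one and the same $L$, and Proposition~\ref{prop-energy} bounds every $\nabla^jR$ on $\Omega$. Condition (iii) follows from Lemma~\ref{lem-frame}(i), and condition (i) is part of \eqref{eq-near}.
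\end{pr}

\section{Maximality and inextendibility}\label{sec-main}

We first show that the complement of a maximal development cannot be touched from within along a spacelike plane. For smooth vacuum extensions, touching by a spacelike hypersurface goes back to Choquet-Bruhat and Geroch \cite{CBG69}.

\begin{lem}\label{lem-touch}
Let $\tilde M$ be a log-Lipschitz extension of a maximal development $M$. Suppose that, in a chart of $\tilde M$, an open Euclidean ball is contained in $M$ and has a boundary point $q\notin M$. Then its tangent hyperplane at $q$ is not spacelike.
\end{lem}
\begin{pr}
Assume that it is. After an affine change of coordinates, $q=0$, $\tilde g(0)=\eta$, and the ball is an ellipsoid in $\{t<0\}$ tangent to $\{t=0\}$ at the origin. Reversing the time orientation if necessary, $\partial_t$ is future-directed. For large $\kappa$ and then small $b$, the set $\bar\Omega\setminus\{0\}$ lies in the ellipsoid and defines a cap satisfying \eqref{eq-near}. By Theorem~\ref{thm-cap} and Proposition~\ref{prop-cont}, some geodesic converges both to $q$ and to a point of $M$. Hence $q\in M$, a contradiction.
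\end{pr}

To turn this into a statement about curves we use the weak invariance theorem for differential inclusions \cite[Ch.~4, Sec.~2]{CLSW98}. Let $A\subseteq\R^{n+1}$ be closed, and let $F$ be a bounded, upper semicontinuous set-valued map on $\R^{n+1}$ with non-empty compact convex values. Call $\zeta\ne0$ a \emph{proximal normal} at $x\in A$ if, for some $\eps>0$, the open ball with centre $x+\eps\zeta$ and radius $\eps|\zeta|$ misses $A$. The theorem states that if
\begin{equation}\label{eq-prox}
\min_{v\in F(x)}\zeta\cdot v\le0
\end{equation}
for all such $x$ and $\zeta$, then each point of $A$ is the initial point of a Lipschitz curve $\alpha\colon[0,\infty)\to A$ with $\dot\alpha\in F(\alpha)$ almost everywhere.

\begin{thm}\label{thm-main}
Let $M$ be the maximal development of smooth vacuum initial data, and let $\tilde M$ be a log-Lipschitz extension of $M$. Then every point of $\tilde M\setminus M$ lies on an inextendible causal curve of $\tilde M$ that does not meet $M$.
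\end{thm}
\begin{pr}
Let $p\in\tilde M\setminus M$. Choose an open coordinate ball $U$ about $p$ on which $\tilde g$ is close to $\eta$ and $\partial_t$ is future-directed. Let $\chi\ge0$ be continuous, compactly supported in $U$ and equal to $1$ near $p$. Set $A=\R^{n+1}\setminus(U\cap M)$ and
\[
F(x)=\{\chi(x)v:\tilde g_x(v,v)\le0,\ dt(v)=-1\}
\]
for $x\in U$, with $F=\{0\}$ elsewhere. This map is continuous and bounded, with non-empty compact convex values.

Suppose that \eqref{eq-prox} fails for a proximal normal $\zeta$ at $x$. Then $x\in U\setminus M$, and $\zeta$ is positive on all past-directed causal vectors at $x$. Its kernel is therefore spacelike. For small $\eps$ the corresponding ball lies in $U\cap M$, contradicting Lemma~\ref{lem-touch}. So \eqref{eq-prox} holds, and a non-constant past-directed causal curve in $\tilde M\setminus M$ starts at $p$.

Parametrise such curves by arclength for a complete Riemannian metric, and choose a maximal one by Zorn's lemma. If it had finite length, it would have an endpoint in the closed set $\tilde M\setminus M$ and could be prolonged from there. Hence it has infinite length and is past inextendible. The same argument applies to the future, and we concatenate the two curves.
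\end{pr}

For a Cauchy hypersurface $\Sigma$ of $M$, let $\tilde D(\Sigma)$ be the set of points $p\in\tilde M$ such that every inextendible causal curve through $p$ meets $\Sigma$. Its boundary is the Cauchy horizon of $\Sigma$.

\begin{cor}\label{cor-gh}
Let $M$ be the maximal development of smooth vacuum data on $\Sigma$. Then $\tilde D(\Sigma)=M$ in every log-Lipschitz extension. If $\Sigma$ is compact, $M$ has no globally hyperbolic log-Lipschitz extension.
\end{cor}
\begin{pr}
The inclusion $M\subseteq\tilde D(\Sigma)$ holds because $\Sigma$ is a Cauchy hypersurface of $M$. The reverse inclusion is Theorem~\ref{thm-main}.

Let $\Sigma$ be compact and $\tilde M$ globally hyperbolic. By \cite{Sae16} there is a smooth globally hyperbolic metric on $\tilde M$ with wider light cones. Hence there is a smooth temporal function $t$ that maps every inextendible causal curve onto $\R$. The flow of a smooth $\tilde g$-timelike vector field $Z$ with $dt(Z)=1$ identifies $\tilde M$ with $\R\times S$. Since $\Sigma$ is compact and transverse to $Z$, the projection $\Sigma\to S$ is a finite covering. Its sheets are ordered by $t$ and $\Sigma$ is connected, so $\Sigma$ is the graph of a bounded function on $S$. Every inextendible causal curve crosses this graph. Thus $\tilde M=\tilde D(\Sigma)=M$, which is impossible for an extension.
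\end{pr}

We now express the theorem in terms of the causal boundary of $M$. Recall that a \emph{TIP} is the chronological past in $M$ of a future inextendible timelike curve \cite[Sec.~6.8]{HE73}. We call a TIP a \emph{first singularity} if it contains no other TIP, cf.\ \cite{Daf05}. The future causal boundary is \emph{spacelike} if every TIP has this property. Finally, $M$ is \emph{future one-connected} if any two future-directed timelike curves with the same endpoints are homotopic through such curves \cite{Sbi18}.

\begin{cor}\label{cor-first}
Let $\tilde M$ be a log-Lipschitz extension of a maximal development $M$, and let $p\in\partial^+M$ be reached by the timelike curve $\gamma$.
\begin{enumerate}[label=(\roman*)]
\item The point $p$ is the future endpoint of a non-constant causal curve in $\partial^+M$.
\item If $\tilde M$ is strongly causal, or if $M$ is future one-connected, then the TIP defined by $\gamma$ is not a first singularity.
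\end{enumerate}
\end{cor}
\begin{pr}
We combine a push-up argument as in \cite{CG12} with the homotopy argument of \cite{Sbi18}. Choose a convex chart $U$ centred at $p$, with $\tilde g$ close to $\eta$, in which $\gamma$ is the negative $t$-axis. Fix $z=(-h,0)$ with $h$ small, and let $0<d\ll h$. By Theorem~\ref{thm-main} there is a causal curve $\alpha\colon[-d,0]\to U\setminus M$, parametrised by $t$, with $\alpha(0)=p$.

For a large constant $C'$ and small $\eps>0$ set
\[
\rho_\eps(s)=\eps^{\exp(C's)},\qquad\alpha_\eps(s)=\alpha(s)-\rho_\eps(s)\partial_t.
\]
Then $\dot\rho_\eps=-C'\omega(\rho_\eps)$, and $\rho_\eps\to0$ uniformly as $\eps\to0$. The curve $\alpha_\eps$ is timelike, because almost everywhere
\[
\tilde g(\dot\alpha_\eps,\dot\alpha_\eps)\le-|\dot\rho_\eps|+C\omega(\rho_\eps)<0.
\]

For $s\in[-d,0]$ let $c_s$ be the straight segment from $z$ to $\alpha_\eps(s)$, followed by $\alpha_\eps|_{[s,0]}$. These are timelike curves from $z$ to $(-\eps,0)$, and $c_0\subseteq M$. The set of $s$ with $c_s\subseteq M$ is open. It is also closed, since all such curves lie in one compact causal diamond of $M$. Hence $c_{-d}\subseteq M$. Letting $\eps$ vary, we see that a short vertical segment $\beta$ ending at $\alpha(-d)$ lies, apart from its endpoint, in the TIP $P$ of $\gamma$. Thus $\alpha(-d)\in\partial^+M$. The same holds for all smaller $d$, which proves (i).

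The curve $\beta$ defines a TIP $P'\subseteq P$. If $P'=P$, a timelike curve $c$ in $M$ runs from $(-d/2,0)$ to a point $x$ of $\beta$, which we may take arbitrarily close to $\alpha(-d)$. As $t(x)<-d$, this curve must leave $U$. For small $d$ this contradicts strong causality at $p$.

Suppose instead that $M$ is future one-connected. Then the curve from $z$ along $\gamma$ and $c$ to $x$ is timelike homotopic to the straight segment from $z$ to $x$. Timelike curves from $z$ to $x$ within $U$ stay in a fixed compact subset of $U$. So the whole homotopy remains in $U$, again a contradiction. Hence $P'\ne P$.
\end{pr}

\begin{cor}\label{cor-space}
Let $M$ be a maximal development. Suppose that, in each of the two time directions, $M$ is timelike geodesically complete or has a spacelike causal boundary. Then $M$ has no strongly causal log-Lipschitz extension. If $M$ is future one-connected, it has no log-Lipschitz extension at all.
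\end{cor}
\begin{pr}
In any extension $\partial^+M\cup\partial^-M\ne\emptyset$ \cite[Lemma~2.17]{Sbi18}, say $\partial^+M\ne\emptyset$. Since $M$ is globally hyperbolic, it is then future timelike geodesically incomplete \cite{GLS18}. By Corollary~\ref{cor-first}(ii), its future causal boundary is not spacelike either.
\end{pr}

\begin{ex}
The assumption in Corollary~\ref{cor-first}(ii) cannot be dropped. The flat metric $-dt^2+t^2dx^2+dy^2+dz^2$ on $(-\infty,0)\times T^3$ is a maximal development. Its TIPs are the sets on which the distance of $(y,z)$ from a given point is less than $|t|$, so none contains another. Nevertheless it has the smooth Misner extension, whose Cauchy horizon contains closed null curves.

The field equations are also essential. The metric $-dt^2+(1+|t|^{3/2})^2|dy|^2$ on $\{t<0\}$ has unbounded scalar curvature, yet it extends in $C^1$ across the spacelike hypersurface $\{t=0\}$.
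\end{ex}

\section{A breakdown criterion}\label{sec-break}

In four dimensions a single timelike vector field can replace the frame of Section~\ref{sec-curv}, and its derivative need only be integrable in time. No extension is assumed in this section.

\begin{thm}\label{thm-break}
Let $M$ be a four-dimensional maximal development with $\Ric=0$. Suppose that $M$ contains a region $[0,t_*)\times\Sigma$, with $\Sigma$ a closed manifold and $t_*<\infty$, on which $g=-N^2dt^2+h_t$ and $c\le N\le1/c$ for some $c>0$. Let $k$ be the second fundamental form of the slices $\Sigma_t$ and $\bar\nabla$ their gradient. If
\[
\int_0^{t_*}\big(\|k\|_{L^\infty(\Sigma_t)}+\|\bar\nabla\log N\|_{L^\infty(\Sigma_t)}\big)\,dt<\infty,
\]
then the region is relatively compact in $M$. In particular, the solution continues smoothly beyond it.
\end{thm}
\begin{pr}
Let $T=N^{-1}\partial_t$. We measure tensors with the Riemannian metric $g_T=g+2T^\flat\otimes T^\flat$, and write $\|\cdot\|_p$ for the $L^p$-norm on $\Sigma_t$. By assumption $a(t)=1+\|\nabla T\|_\infty$ is integrable. Hence the $h_t$ converge uniformly to a continuous Riemannian metric, and the scalar Sobolev inequalities hold uniformly in $t$. The Bel--Robinson energy estimate, and the estimate obtained from \eqref{eq-wave} and \eqref{eq-Q} with multiplier $T$ and inner product $g_T$, give by Gronwall's lemma
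\begin{equation}\label{eq-en}
\|R\|_2\lesssim1,\qquad\|\nabla^lR\|_2\lesssim1+\sum_{i+j=l-1}\int_0^t\big\||\nabla^iR||\nabla^jR|\big\|_2\quad(l\ge1).
\end{equation}
Fix $t_2\in[t_*/2,t_*)$ and let
\[
Y=2+\sup_{t\le t_2}\big(\|\nabla R\|_2+\|R\|_6\big),\qquad\ell=Y^{-3/4}.
\]
Implicit constants are independent of $t_2$. We first bound $Y$, and may assume that it is large. By interpolation, $\|R\|_4\lesssim Y^{3/4}$ on $[0,t_2]$.

\emph{Step 1: smoothing $T$ in time.} Let $T_s$ be the vector field that equals $T$ on $\Sigma_s$ and is parallel along the $t$-lines. Then $\nabla_t\nabla_iT_s=\pm R(\partial_t,\partial_i)T_s$, and so, with integrals along the $t$-lines,
\begin{equation}\label{eq-Ts}
|T_s-T|\lesssim\Big|\int_s^ta\Big|,\qquad|\nabla T_s|\lesssim a(s)+\Big|\int_s^t|R|\Big|.
\end{equation}
Cover $[0,t_2]$ by subintervals of length $\ell$ with bounded overlap, admitting a partition of unity with derivatives $O(1/\ell)$. In each subinterval choose $s$ with $a(s)\lesssim1/\ell$. Patch the fields $T_s$ together and normalise. For large $Y$ we obtain a unit timelike field $X$, uniformly close to $T$, with
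\[
\big\||\nabla X||R|\big\|_2\lesssim\ell^{-1}+\ell\,Y^{3/2}\lesssim Y^{3/4}.
\]
Put $W_{\mu\nu\alpha}=R_{\mu\nu\alpha\beta}X^\beta$, let $w$ be its norm with respect to $g_X$, and set $G=|\nabla R|+|\nabla X||R|$. In dimension four, a Ricci-flat curvature tensor is determined by its electric and magnetic parts. Hence $w$ is comparable to $|R|$. Also $|\nabla W|+|\nabla w|\lesssim G$, so that $\|R\|_6\lesssim1+\|G\|_2$.

\emph{Step 2: interpolation at each dyadic level.} Fix a smooth $\psi\colon\R\to[0,1]$ with $\psi=0$ on $(-\infty,\frac12]$ and $\psi=1$ on $[1,\infty)$. For $m=1,2,4,\dots$ set
\[
\psi_m=\psi(w/m),\qquad f_m(t)=\|\psi_m\|_2,\qquad d_m(t)=\|1_{\{w\ge m/2\}}G/w\|_2,
\]
using here the fixed volume form of $h_0$. Then
\begin{equation}\label{eq-lev}
mf_m\lesssim1,\qquad|(f_m^2)'|\lesssim f_md_m,\qquad\sum_m(md_m)^2\lesssim\|G\|_2^2.
\end{equation}
Let $\phi^{\mu\nu\alpha}$ be $\psi_m^2W/w$ with indices raised by $g_X$. Then $|\nabla\phi|\lesssim\psi_mG/w$. Define $V^\mu=2\phi^{\mu\nu\alpha}\nabla_\nu T_\alpha$. Since $[\nabla_\mu,\nabla_\nu]T_\alpha=R_{\mu\nu\alpha\beta}T^\beta$ and $X$ is close to $T$,
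\[
\dv V\ge\tfrac14m\psi_m^2-Ca\,\psi_mG/w.
\]
The flux $F(t)$ of $V$ through $\Sigma_t$ therefore satisfies
\[
|F|\lesssim af_m^2,\qquad C^{-1}mf_m^2\le F'+Caf_md_m.
\]
Divide by $f=(f_m^2+\eps^2)^{1/2}$. We have $F'/f=(F/f)'+Ff'/f^2$, and $|Ff'|/f^2\lesssim ad_m$ by \eqref{eq-lev}. Integrating over $[0,s]$, multiplying by $m$ and letting $\eps\to0$, we find
\[
\int_0^sm^2f_m\lesssim a(s)+\int_0^sa\,md_m.
\]
Since $\int_{\{w>Y^3\}}w^4\le Y^{-6}\|w\|_6^6\lesssim1$, we have $\|R\|_4^2\lesssim1+\sum_{m\le Y^3}m^2f_m$. This sum has $O(\log Y)$ terms, so by \eqref{eq-lev} and the Cauchy--Schwarz inequality
\begin{equation}\label{eq-L4}
\int_0^s\|R\|_4^2\lesssim a(s)\log Y+(\log Y)^{1/2}\int_0^sa\|G\|_2.
\end{equation}

\emph{Step 3: curvature bounds.} Given $t\le t_2$, choose $s\in[t-\ell,t]$ with $a(s)\lesssim1/\ell$, or $s=0$ if $t<\ell$. Then $\int_s^t\|R\|_4^2\lesssim\ell\,Y^{3/2}=Y^{3/4}$. Combining \eqref{eq-en} for $l=1$ with \eqref{eq-L4} and Step~1 gives
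\[
\|G(t)\|_2\lesssim Y^{3/4}\log Y+(\log Y)^{1/2}\int_0^ta\|G\|_2.
\]
By Gronwall's lemma,
\[
Y\lesssim1+\sup_{t\le t_2}\|G\|_2\lesssim Y^{3/4}(\log Y)\,e^{C\sqrt{\log Y}}.
\]
Thus $Y$ is bounded independently of $t_2$.

By \eqref{eq-Ts}, the field $T_0$ now satisfies $\|\nabla T_0\|_6\lesssim1$. Apply the scalar Sobolev inequalities to the $g_{T_0}$-norm of a tensor $U$, and absorb the terms containing $\nabla T_0$ by interpolation. This yields
\[
\|U\|_6\lesssim\|\nabla U\|_2+\|U\|_2,\qquad\|U\|_\infty\lesssim\|\nabla U\|_4+\|U\|_2.
\]
Let $l\ge2$ and assume that $\|\nabla^iR\|_2\lesssim1$ for $i<l$. If $i\le j$ and $i+j=l-1$, then $\|\nabla^iR\|_6\|\nabla^jR\|_3\lesssim1+\|\nabla^lR\|_2$. So \eqref{eq-en} and Gronwall's lemma bound $\|\nabla^lR\|_2$. Hence all $\nabla^jR$ are bounded pointwise.

\emph{Step 4: continuation.} Fix $y_0\in\Sigma$, with local coordinates $y$ in which the limit metric $h_{t_*}$ is Euclidean at $y_0$. Transport a local frame on $\Sigma_0$ parallel along the $t$-lines. As in \eqref{eq-Ts}, the resulting frame has bounded covariant derivative. The components of $T$ and $\partial_{y^i}$ in it have $t$-derivative $O(a)$, so they extend continuously to $t=t_*$. Therefore conditions (i)--(iii) of Proposition~\ref{prop-cont} hold on a one-sided neighbourhood of $(t_*,y_0)$, and in particular on a small cap with this tip.

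We obtain a geodesic $\gamma$ that tends to $(t_*,y_0)$ in coordinates and has an endpoint in $M$. A parallel frame along $\gamma$ converges there. All points of the region close to $(t_*,y_0)$ are joined to points $\gamma(s)$, with $s$ close to $0$, by curves that are short when measured in the parallel transport of this frame. Hence they lie in a compact neighbourhood of $\gamma(0)$. As $\Sigma$ is compact, the theorem follows.
\end{pr}

\section{Relation to other results on low regularity inextendibility}\label{sec-rel}

The main theorem of \cite{GKS19} excludes all extensions as regular Lorentzian length spaces, a class that contains the strongly causal Lipschitz spacetimes \cite{GL18}. It requires that every inextendible timelike geodesic has infinite length. Corollary~\ref{cor-space} replaces this requirement, for maximal vacuum developments, by a condition on the causal structure that allows every observer to have a finite lifetime. In return, our extensions have to be manifolds.

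Hawking's singularity theorem is known for Lipschitz metrics \cite{CGHKS25}, and for certain H\"older metrics with $L^p$-curvature \cite{KRSV26}. These results show that incompleteness persists in rough spacetimes that satisfy an energy condition. Corollary~\ref{cor-gh} is complementary. For smooth vacuum data on a closed manifold, it shows that no globally hyperbolic Lipschitz spacetime goes any further than the classical solution, whether or not it satisfies an energy condition.

For Schwarzschild, Kasner and related explicit solutions, the results of \cite{Sbi18,Mie24,Mos26} are stronger than ours, since they exclude continuous extensions. The point of Theorem~\ref{thm-main} is that it applies to every smooth vacuum solution. The results of \cite{Sbi24,LS26}, and the recent preprint \cite{OAI26} on square-integrable connections near Kerr, concern Cauchy horizons. This is precisely the case that Theorem~\ref{thm-main} leaves aside. We do not prove strong cosmic censorship. We show that its Lipschitz formulation can fail only at Cauchy horizons, as is classical for smooth vacuum extensions.

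Klainerman and Rodnianski \cite{KR10} proved the continuation of constant mean curvature foliations in four dimensions under a uniform bound on $k$ and $\bar\nabla\log N$. Wang \cite{Wan12} reduced the hypothesis to the integral condition of Theorem~\ref{thm-break}. Their proofs use the elliptic equations of that gauge and a parametrix on null cones. Theorem~\ref{thm-break} uses neither. It assumes the two-sided bound on the lapse, which in their setting is derived from the lapse equation, and it continues the spacetime rather than the foliation. The bounded $L^2$ curvature theorem \cite{KRS15} gives a different continuation principle, for maximal foliations in four dimensions. The slices provided by a rough extension satisfy neither gauge condition.

Our argument stops at the log-Lipschitz modulus. For a H\"older metric, the construction in Lemma~\ref{lem-frame} would give a bound $L$ that grows like a power of the curvature, and the estimate in Theorem~\ref{thm-cap} would no longer close. Whether a first singularity of a smooth vacuum solution can admit a H\"older continuous extension remains open.

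\end{document}
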